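# Theta graphs and the homeomorphism groups of aspherical manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed oriented aspherical smooth 4-manifold has infinitely many independent diffeomorphisms that are pseudo-isotopic to the identity but not topologically isotopic to it. Its smooth and topological Torelli groups have infinite first Betti number. The smooth and topological mapping class groups of $T^4$ are not finitely generated. In every dimension $d\ge4$, the group $\pi_{d-4}\mathrm{Homeo}(X)$ contains $\mathbb Z^\infty$ for every closed oriented aspherical smooth $d$-manifold $X$. The main tool is a topological theta-graph obstruction that needs no framing, acyclicity or curvature hypothesis. It also shows that the lower bounds of Ohta and Watanabe for spherical 3-manifolds hold for homeomorphisms.

## 1. Introduction

Throughout, $X$ is a connected oriented smooth manifold without boundary, of dimension $d\ge4$, and $\pi=\pi_1X$. We write $\mathrm{Diff}(X)\subset\mathrm{Homeo}(X)\subset\mathrm{Map}(X)$ for the spaces of compactly supported self-maps, based at the identity. Compact families have a common compact support. For a compact manifold with boundary we use its interior, which gives the usual groups relative to the boundary.

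In either category, the *Torelli group* consists of the mapping classes that are homotopic to the identity. We write $\mathbb Z^\infty$ for the free abelian group of countably infinite rank.

### Previous results

On closed aspherical manifolds of dimension at most three, homotopic homeomorphisms are isotopic. In high dimensions, the Farrell–Jones conjecture implies that homeomorphisms and homotopy equivalences have the same rational homotopy groups in a stable range; see [Lü, §7]. In dimension four, and beyond the stable range, the closest results are these.

- Budney and Gabai [BG1, BG2] proved that $\pi_{d-4}\mathrm{Diff}$ and $\pi_{d-4}\mathrm{Homeo}$ are not finitely generated for $S^1\times D^{d-1}$ and for closed hyperbolic manifolds. For further computations on solid tori see [LM].
- Niu [Ni] proved that both Torelli groups of a closed oriented negatively curved 4-manifold have infinite first Betti number. Like [BG2], this uses curvature to compactify a covering space to $S^1\times D^3$.
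- Watanabe [Wa] detected theta-graph diffeomorphisms smoothly, using framings and acyclic local systems. Ohta and Watanabe [OW] deduced lower bounds for the rank of $\pi_0\mathrm{Diff}(M\times I,\partial)$ when $M$ is a spherical 3-manifold.
- Lin, Xie and Zhang [LXZ] obtained infinite rank, in both categories, for $M\times I$ when $M$ is a compact oriented 3-manifold with infinite fundamental group.
- Galvin and Nonino [GN] found homeomorphisms of certain products $M\times S^1$ that are pseudo-isotopic but not isotopic to the identity. Cha [Ch] obtained infinite rank for many 4-manifolds containing a disc with a dual sphere in the boundary. Exotic diffeomorphisms of some aspherical 4-manifolds were constructed in [KLMM].

### New results

**Theorem A.** *Let $X$ be aspherical with $\pi\ne1$. Then $\pi_{d-4}\mathrm{Diff}(X)$ contains a subgroup $\mathbb Z^\infty$ that injects into $\pi_{d-4}\mathrm{Homeo}(X)$ and maps trivially to $\pi_{d-4}\mathrm{Map}(X)$. It can be supported in a tubular neighbourhood of any given essential circle.*

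*If $d=4$, its elements are smoothly pseudo-isotopic to the identity, and $H_1(-;\mathbb Q)$ is infinite-dimensional for both the smooth and the topological Torelli group.*

There is no further hypothesis on $\pi$ or on the universal cover.

**Theorem B.** *Let $X$ be a closed aspherical 4-manifold with $\pi$ residually finite. In either category, the Torelli group is not the normal closure of finitely many elements of the mapping class group. In particular, $\pi_0\mathrm{Diff}(X)$ and $\pi_0\mathrm{Homeo}(X)$ are not finitely generated when $X$ is $T^4$ or a product of two closed surfaces of genus at least two.*

A *triple* means an ordered triple of distinct elements of $\pi$. Let $\Pi=\pi\times\pi$ act on $\pi$ by $(g,h)a=gah^{-1}$. Write $[a,b,c]$ for the characteristic function of the $\Pi$-orbit of a triple, and put
$$\Theta(a,b,c)=\sum_{\sigma\in S_3}\operatorname{sgn}(\sigma)^{d-1}\Big([\sigma(a,b,c)]+[\sigma(a^{-1},b^{-1},c^{-1})]\Big).$$
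Let $\mathcal A_d(\pi)$ be the real span of these functions. For finite $\pi$, the complexification of $\mathcal A_4(\pi)$ is isomorphic to the space $(\bigwedge^3\mathbb C\pi)^{\Pi\rtimes\mathbb Z_2}$ of [OW].

**Theorem C.** *The image of $\pi_{d-4}\mathrm{Diff}(X)$ in $\pi_{d-4}\mathrm{Homeo}(X)$ contains a free abelian group with one generator for each member of any linearly independent family $\Theta(\tau_j)$, in each of these cases:*

1. *$X=T^d$;*
2. *$X$ is closed and aspherical, and nontrivial elements of $\pi$ have cyclic centralisers;*
3. *$X$ is the interior of $M\times I$, for a compact oriented irreducible 3-manifold $M$.*

*The generators are the theta classes constructed in Section 3.*

So the bounds of [OW] are topological. For example, their computation gives rank at least $27$ for $\pi_0\mathrm{Homeo}(\Sigma(2,3,5)\times I,\partial)$.

We do not treat non-orientable or non-smoothable manifolds, and we prove no upper bounds.

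### Method

The equivariant theta invariant of Marché, Lescop [Le] and Watanabe is a triple product of primitives of the Thom form of the diagonal. Such primitives do not exist in general. We instead use a primitive of the *difference* between a Thom form and its pullback under a family of maps. Homeomorphisms then enter only through the fact that nearby smooth maps have small point preimages.

The resulting obstruction has an indeterminacy (Section 2). For aspherical manifolds we bound it using a Frobenius congruence for traces, an idea of Zalesskii and Bass [Ba] (Section 5).

Our families (Section 3) are modelled on Watanabe's theta surgery and the Budney–Gabai barbell. We evaluate the obstruction on them by the localisation method of Kuperberg–Thurston [KT] and Lescop. The proofs of Theorems A–C use no results from these papers.

## 2. The obstruction

Put $k=d-3$ and $B=I^k$, with coordinates $(s,u)\in I\times I^{k-1}$. Let
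$$\Gamma=\pi_k(\mathrm{Map}(X),\mathrm{Homeo}(X)).$$
Its elements are represented by families over $B$ that consist of homeomorphisms on the face $s=1$ and are the identity on the other faces. Pointwise composition makes $\Gamma$ a group, abelian if $k\ge2$. Put $\Gamma_3=[\Gamma,[\Gamma,\Gamma]]$. There is an exact sequence of groups
$$\pi_k\mathrm{Homeo}(X)\to\pi_k\mathrm{Map}(X)\to\Gamma\xrightarrow{\ \partial\ }\pi_{d-4}\mathrm{Homeo}(X)\to\pi_{d-4}\mathrm{Map}(X),\tag{1}$$
and $\ker\partial$ is central. Homology and cohomology have real coefficients unless stated otherwise.

### 2.1 Diagonals and relations

Let $Y=\widetilde X\times\widetilde X$ and $\Delta_a=\{(x,y):x=ay\}$ for $a\in\pi$. These diagonals are disjoint, and $\Pi$ permutes them according to its action on $\pi$.

Let $\Pi_a,\Pi_{ab},\Pi_{abc}$ be the pointwise stabilisers of the indicated elements, and let $Y_a,Y_{ab},Y_{abc}$ be the corresponding quotients of $Y$. Thus $Y_1$ is the quotient by the diagonal action, and it contains $\Delta=\Delta_1/\pi\cong X$. We identify forms on $Y_1$, and subsets of it, with their lifts to $Y$. A subscript $a$ on such an object denotes its pullback under $(x,y)\mapsto(x,ay)$.

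If $K\subset Y_1$ is compact, so is
$$\coprod_{[a,b,c]}(K_a\cap K_b\cap K_c)/\Pi_{abc},\tag{2}$$
since it is closed in the threefold fibre product of $K$ over $X\times X$. The same holds for pairs. This gives convergence of all the integrals below.

For a triple $(a,b,c)$, the image of $\Delta_a$ in $Y_{bc}$ is a closed submanifold missing $\Delta_b$ and $\Delta_c$. Denote its dual class by
$$[\Delta_a]_{bc}\in H^d(Y_{bc},\Delta_b\cup\Delta_c).$$
Let $\mathcal R(X)$ be the vector space of functions on triples of the form
$$(a,b,c)\longmapsto\lambda_{bc}[\Delta_a]_{bc}+\lambda_{ca}[\Delta_b]_{ca}+\lambda_{ab}[\Delta_c]_{ab},\tag{3}$$
where $(\lambda_{bc})_{b\ne c}$ is a $\Pi$-invariant family of linear functionals on these cohomology groups.

**Theorem 2.1.** *Let $X$ be arbitrary, and let $(\tau_j)$ be a countable family of triples. There are commuting elements $\theta_j\in\Gamma$, with each $\partial\theta_j$ represented by diffeomorphisms, such that for finite products*
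$$\prod_j\theta_j^{n_j}\in\Gamma_3\quad\Longrightarrow\quad\sum_jn_j\Theta(\tau_j)\in\mathcal R(X).$$

The proof ends in Section 4.

### 2.2 Propagators

Fix a complete Riemannian metric on $X$. A *tube* is a neighbourhood
$$N=\{\operatorname{dist}(x,y)<\varepsilon(x)\}$$
of $\Delta$ in $Y_1$, where $\varepsilon:X\to(0,1)$ is smooth and less than half the injectivity radius. The sets $\overline N_a$ are pairwise disjoint.

A *Thom form* is a closed $d$-form supported in a tube, with integral one on each $\{x\}\times\widetilde X$. The letter $U$ denotes a Thom form satisfying $\iota^*U=(-1)^dU$, where $\iota(x,y)=(y,x)$. Such forms exist with arbitrarily thin support.

Let $C=I^j$ with $j\ge1$, and let $\Phi:C\to\mathrm{Map}(X)$ be a smooth family equal to the identity at the origin. Lift it to $\widetilde X$, starting from the identity. Applying the lift to both coordinates gives a proper $\Pi$-equivariant map
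$$\Psi:C\times Y\to Y$$
that carries $C\times\Delta_a$ into $\Delta_a$. We always work with tubes $N'\subset N$ and a form $U$ such that
$$\Psi(C\times\overline{N'})\subset N,\qquad\operatorname{supp}U\subset N'.\tag{4}$$

A *propagator* is a compactly supported $(d-1)$-form $\eta$ on $C\times Y_1$ such that
$$U':=\Psi^*U+d\eta\quad\text{is supported in }C\times N'.$$
Each slice of $U'$ is then a Thom form, because the lifted maps have degree one. Where $\Psi^{-1}(\operatorname{supp}U)$ lies in $N'$, the zero form is a propagator. By (4),
$$d\eta_b=0\quad\text{on }C\times N'_a\qquad(a\ne b).\tag{5}$$

**Lemma 2.2.** *A propagator given near $\partial C$ extends over $C$ if $\int_{\partial C\times Y_1}\eta\wedge\Psi^*\psi=0$ for every closed $(d+j)$-form $\psi$ on $Y_1$. If $X$ is aspherical, it always extends.*

*Proof.* First extend $U'-U$ to a closed compactly supported form on $C\times N'$. The obstruction lies in
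$$H_c^{d+1}(\operatorname{int}C\times N')\cong H_{d+j-1}(X).$$
This group vanishes unless $j=1$ and $X$ is closed. In that case the obstruction is the difference of the fibre integrals at the two ends, which is zero.

Now extend $\eta$ arbitrarily, with compact support. The form
$$\kappa=\Psi^*U+d\eta-U'$$
is closed and compactly supported in $\operatorname{int}C\times Y_1$. It suffices to find a compactly supported primitive and subtract it from $\eta$. By Poincaré duality, we need $\kappa$ to pair trivially with $H^{d+j}(C\times Y_1)$. If $X$ is aspherical, this group is zero, since $Y_1\simeq X$.

In general $\Psi:C\times Y_1\to Y_1$ is a homotopy equivalence, so each class has a representative $\Psi^*\psi$. As $H^{d+j}(\overline N)=0$, we may take $\psi=0$ on $N$. Then $\kappa\wedge\Psi^*\psi=d\eta\wedge\Psi^*\psi$ by (4), and Stokes' theorem finishes the proof. ∎

### 2.3 The triple product

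We now omit most wedge signs. A propagator over $B$ is *based* if it vanishes near $\partial B$. For such a propagator, define
$$\beta=\int_0^s(\partial_s\lrcorner\,\eta)\,ds,\qquad
\Xi_{abc}=\eta_a\eta_b\eta_c-(-1)^d\sum_{\rm cyc}U'_a\,\beta_b\,\eta_c,$$
$$J(\eta)(a,b,c)=\int_{B\times Y_{abc}}\Xi_{abc}.$$
The sum is over cyclic permutations of $(a,b,c)$.

Call a based propagator *clean* if, for all forms $\psi$ on $Y_1$ and $Y_{ab}$ respectively,
$$\int_{B\times Y_1}\eta\,\Psi^*\psi=0,\tag{C1}$$
$$\int_{B\times Y_{ab}}\eta_a\eta_b\,\Psi^*\psi=0\qquad(a\ne b).\tag{C2}$$

**Proposition 2.3.** *Let $\Phi$ be a smooth family over $C=B\times I$ for which zero is a propagator near $(\partial B\times I)\cup(B\times1)$. If $\eta$ is a clean propagator over $B\times0$, then $J(\eta)\in\mathcal R(X)$.*

*Suppose instead that $X$ is aspherical, $\pi'\lhd\pi$, and $\eta$ is based and satisfies (C2) whenever $a^{-1}b\in\pi'$. Then $J(\eta)$ agrees with an element of $\mathcal R(X)$ on all triples in $\pi'$.*

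*Proof.* Make the family constant in the last coordinate near $B\times0$. By Lemma 2.2, extend $\eta$ over $C$ so that it vanishes near the other faces. Define $\beta$ and $\Xi$ over $C$ by the same formulas.

By (5), $d\beta_b=\eta_b$ and $d\eta_c=0$ on $C\times N'_a$. Hence
$$d(U'_a\beta_b\eta_c)=(-1)^dU'_a\eta_b\eta_c.$$
Also $d(\eta_a\eta_b\eta_c)=\sum_{\rm cyc}(d\eta_a)\eta_b\eta_c$. Therefore
$$d\Xi_{abc}=-\sum_{\rm cyc}(\Psi^*U_a)\,\eta_b\eta_c.\tag{6}$$

For a $d$-form $\psi$ on $Y_{bc}$ vanishing on $N_b\cup N_c$, put
$$\lambda_{bc}(\psi)=\int_{C\times Y_{bc}}(\Psi^*\psi)\,\eta_b\eta_c.$$
If a $(d-1)$-form $\psi'$ vanishes on $N_b\cup N_c$, then (4) gives $(\Psi^*\psi')d\eta_b=(\Psi^*\psi')d\eta_c=0$. Stokes' theorem and (C2) now give $\lambda_{bc}(d\psi')=0$. So $\lambda_{bc}$ defines a functional on $H^d(Y_{bc},\Delta_b\cup\Delta_c)$. These functionals form a $\Pi$-invariant family.

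The class $[\Delta_a]_{bc}$ is represented by $\sum_{a'\in\Pi_{bc}a}U_{a'}$. Unfolding this sum gives
$$\lambda_{bc}[\Delta_a]_{bc}=\int_{C\times Y_{abc}}(\Psi^*U_a)\,\eta_b\eta_c.$$
Integrating (6) proves the first assertion. For the second, use the same argument and set $\lambda_{bc}=0$ when $b^{-1}c\notin\pi'$. ∎

## 3. The theta families

Every triple is $\Pi$-equivalent to one of the form $\tau=(1,g_2,g_3)$. Let $V\subset X$ be an open regular neighbourhood of an embedded wedge of two circles representing $g_2$ and $g_3$.

**Proposition 3.1.** *There is a smooth family $\Phi:B\to\mathrm{Map}(V)\subset\mathrm{Map}(X)$ that consists of diffeomorphisms near $\partial B$, represents an element $\theta\in\Gamma$, and has the following property. Given $N$, take $N'$ sufficiently thin, and then take $U$ with sufficiently thin support. Then $\Phi$ has a clean propagator $\eta$ with*
$$\eta_b=0\text{ on }B\times N'_a\quad(a\ne b),\qquad J(\eta)=\Theta(\tau).$$

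### 3.1 Diffeomorphisms of a handlebody

Let $S\cong S^1\times D^{d-2}$ be a solid torus in $\mathbb R^{d-1}$. Let $E_2,E_3$ be small disjoint round balls in its interior, and let $z_3$ be the centre of $E_3$. Put
$$P=S\setminus\operatorname{int}(E_2\cup E_3),\qquad A=I\times P.$$
After rounding corners,
$$A\cong(S^1\times D^{d-1})\,\natural\,(S^{d-2}\times D^2)\,\natural\,(S^{d-2}\times D^2).$$
Its reduced homology has a basis consisting of a core circle $L_1$ and spheres $L_2,L_3$ parallel to $\partial E_2,\partial E_3$. Choose a dual basis of closed forms:

- $\zeta_1$ on $S$ is dual to a meridian disc missing the balls.
- $\zeta_2$ on $S\setminus\operatorname{int}E_2$ is dual to an arc from $E_2$ to $\partial S$.
- $\zeta_3$ is the pullback of the unit volume form of $S^{d-2}$ by the direction of $z-z_3$.

Arrange that $\operatorname{supp}\zeta_1$, $\operatorname{supp}\zeta_2$ and a slightly larger ball $E_3^+\supset E_3$ are pairwise disjoint.

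Let $B'=[1/3,2/3]^k$ and $D=B'\times I$, a cube of dimension $d-2$ with coordinates $(s,u,v)$. Choose a smooth map $\gamma:D\to\operatorname{int}S\setminus E_2$, equal to $z_3$ near $\partial D$, representing
$$\pm(t-1)\in\mathbb Z[t^{\pm1}]=\pi_{d-2}(S\setminus E_2).$$
The sign will be fixed in §3.5.

With $E_3^+$ small enough, isotopy extension in the $s$-direction gives compactly supported diffeomorphisms $\phi_{s,u,v}$ of $\operatorname{int}S\setminus E_2$ that translate $E_3^+$ by $\gamma(s,u,v)-z_3$. They are independent of $s$ near the face $s=2/3$, and are the identity near the other faces. Thus
$$f_u(v,z)=(v,\phi_{2/3,u,v}(z))$$
is a diffeomorphism of $A$ supported in its interior. Set $f_u=\mathrm{id}$ for $u\notin[1/3,2/3]^{k-1}$.

Define a smooth family $F$ on a neighbourhood of $B\setminus\operatorname{int}B'$ as follows. It is $f_u$ on and near the region $s\ge2/3$, and it is the identity elsewhere. We also write $F$ for its evaluation map.

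**Lemma 3.2.** *There are closed forms $\hat\zeta_i$ on $B'\times A$, equal to $\zeta_i$ near $B'\times\partial A$ and to $F^*\zeta_i$ near $\partial B'\times A$, such that*
$$\int_{B'\times A}\hat\zeta_1\hat\zeta_2\hat\zeta_3=\pm1.$$
*Changing the sign of $[\gamma]$ changes the sign of the integral.*

*Proof.* We have $B'\times A=D\times P$. For $i=1,2$, the form $\phi^*\zeta_i$ on $D\times E_3^+$ vanishes near $\partial D$. Its class in $H^*(D,\partial D)$ is zero. For $i=1$ this holds because $d-2>1$. For $i=2$ it holds because the coefficients of $t-1$ sum to zero.

Write $\phi^*\zeta_i=dw_i$ there, with $w_i=0$ near $\partial D$. Let $\chi$ be zero near $E_3$ and one near $\partial E_3^+$. Define $\hat\zeta_i$ to be $d(\chi w_i)$ on $D\times E_3^+$ and $\phi^*\zeta_i$ elsewhere.

For $i=3$, pull back the volume form by the direction of $\phi(z)-\gamma$. The result has the required values near $\partial D$ and equals $\zeta_3$ on $E_3^+\setminus E_3$. On a thin collar of $\partial S$ or $\partial E_2$, its difference from $\zeta_3$ has a class relative to $\partial D$. This class is the winding number of $\gamma$ about a point of the collar, which is zero. An exact correction in the collars therefore gives $\hat\zeta_3$.

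Since $\zeta_1\zeta_2=0$, the triple product is supported in $D\times E_3^+$, and $w_1dw_2$ is closed there. By Stokes' theorem the integral is
$$\pm\int_{D\times\partial E_3^+}w_1\,dw_2\,\zeta_3=\pm\int_{D\times\{z_3\}}w_1\,\gamma^*\zeta_2.$$
Here $w_1$ is pulled back from a primitive of $\zeta_1$ on the infinite cyclic cover. Up to an overall constant, that primitive equals $n$ on the $n$th lift of $\operatorname{supp}\zeta_2$. If $[\gamma]=\sum c_nt^n$, the last integral is therefore $\pm\sum nc_n=\pm1$. ∎

### 3.2 The embedding and the family

In a small ball about the base point of $V$, choose disjoint $(d-1)$-discs $D_2,D_3$. Let $L_j=\partial D_j$, with based meridian $m_j$ in that ball. Let $L_1$ be an embedded circle following the commutator
$$[\,g_2^{-1}m_2g_2,\ g_3^{-1}m_3g_3\,].$$
Join $L_1$ to $L_2$ and $L_3$ by arcs in the ball. Identify a regular neighbourhood of the union with $A$, matching the $L_i$. Let $A\subset A'\subset A''$ be successive collar enlargements.

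The inclusion $A''\to V$ is trivial on $\pi_1$. Since $V$ is aspherical, it is null-homotopic. Choose a smooth path $q_r$ in $\mathrm{Map}(V)$, stationary near its ends, from the identity to a map $q$ that is constant near $A''$.

Choose a smooth function $\rho:B\to I$ that is zero near $\partial B$ and one near $B'$. Put
$$\Phi=q_\rho\circ F\ \text{ on }B\setminus B',\qquad\Phi=q\ \text{ on }B'.$$
This family is smooth because $q\circ f_u=q$.

From now on $A,A',A'',L_i,D_j$ also denote their lifts at the base point of $\widetilde X$. Among all translates of the discs, $L_1$ crosses only $g_2^{-1}D_2$ and $g_3^{-1}D_3$. It crosses them in that order, and then again in the same order with opposite signs.

### 3.3 A normalised propagator for $q_r$

Let $Q_r=\tilde q_r\times\tilde q_r$, $Q=Q_1$, and $O=\widetilde X\setminus\operatorname{int}A'$. Write $Q_\bullet:I\times Y\to Y$ for the whole family.

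**Lemma 3.3.** *There is a tube $N^*$ with the following property. For every sufficiently thin $U$ there is a compactly supported form $\bar\eta$ on $I\times Y_1$ with $d\bar\eta=U-Q_\bullet^*U$, which is zero near $r=0$ and equals a fixed form $\omega$ near $r=1$. Moreover:*

- *(a) $\bar\eta=0$ on $I\times N_g^*$ for $g\ne1$, and $\iota^*\omega=(-1)^d\omega$.*
- *(b) $\omega=0$ on $A''\times gA''$ for $g\ne1$.*
- *(c) On $A\times O$ we have $\omega=\alpha_0(y)+\sum_{i=1}^3\zeta_i(x)\alpha_i(y)$. The $\alpha_i$ are compactly supported forms on $O$ that vanish on $gA''$ for all $g\ne1$, and $\alpha_1,\alpha_2,\alpha_3$ are closed.*

*Proof.* Start with $\bar\eta=-\int_0^r(\partial_r\lrcorner\,Q_\bullet^*U)\,dr$. This satisfies (a) whenever $Q_r(N^*)\subset N$ for all $r$.

We may change $\omega$ by $d\mu$, for compactly supported $\mu$, by changing $\bar\eta$ by $d(\chi(r)\mu)$ with $\chi$ a step function. All neighbourhoods and cutoff functions below can be fixed independently of $U$. We shrink $N^*$ accordingly.

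For (b), note that $\omega$ is closed near $A''\times gA''$. The homology in degree $d-1$ is generated by $L_1\times gL_j$ and $L_j\times gL_1$, for $j=2,3$. Since $q$ is constant on $L_1$, the form $Q^*U$ vanishes on $L_1\times gD_j$. Hence
$$\int_{L_1\times gL_j}\omega=\pm\int_{L_1\times gD_j}U=\pm L_1\cdot gD_j=0.$$
The other periods vanish by symmetry, so $\omega=d\mu$ near $A''\times gA''$.

This product meets just one diagonal, $\Delta_{g^{-1}}$, and $\mu$ is closed on the tube about it. Restriction from the product to its diagonal is surjective in cohomology. So we may arrange that $\mu=0$ on a fixed smaller tube. Only finitely many $g$ are involved. Cut off these primitives, symmetrise their sum under $(-1)^d\iota^*$, and subtract its differential. This gives (a) and (b).

For (c), work on slight disjoint enlargements of $A$ and $O$. There $d\omega=-Q^*U$ is pulled back from $O$. Thus, for $x_0\in A$, the form $\omega-\omega|_{\{x_0\}\times O}$ is closed. It is compactly supported and vanishes on $A\times gA''$ for $g\ne1$. The relative Künneth theorem gives the expression in (c), up to a term $d\mu$ with $\mu$ compactly supported and zero when $y\in gA''$, $g\ne1$.

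Cut off $\mu$ outside $A\times O$. On $Y_1$, it then vanishes on the sets in (a) and (b), and on the image of $O\times A$. Subtract $d(\mu+(-1)^d\iota^*\mu)$. ∎

Put $X^\circ=\widetilde X\setminus\bigcup_g\operatorname{int}(gA'')$.

**Lemma 3.4.** *Let $(1,b,c)$ be a triple and let $j,l\in\{2,3\}$. Then*
$$\int_{X^\circ}\alpha_1\,(b^*\alpha_j)\,(c^*\alpha_l)=
\begin{cases}\pm1&\text{if }\{(b,j),(c,l)\}=\{(g_2,2),(g_3,3)\},\\0&\text{otherwise.}\end{cases}$$
*The signs do not depend on $U$.*

*Proof.* By (c), $\alpha_i=\pm\int_{x\in L_i}\omega$ for $i=1,2,3$. For $j=2,3$, apply Stokes' formula for integration over $D_j$.

The sphere $q(D_j)$ is null-homotopic in $V$. So $\int_{x\in D_j}Q^*U$ is the differential of a compactly supported function. Consequently, up to sign and such a differential, $\alpha_j$ equals $\int_{x\in D_j}U$. This last form is dual to $D_j$ and supported near it.

Up to signs, we can therefore write on $X^\circ\cup A''$
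$$b^*\alpha_j=\delta-dw,\qquad c^*\alpha_l=\delta'-dw'.$$
Here $\delta,\delta'$ are closed 1-forms dual to $b^{-1}D_j$ and $c^{-1}D_l$. Their supports are disjoint, so
$$(b^*\alpha_j)(c^*\alpha_l)=d\big(w'\delta-w\,c^*\alpha_l\big).$$

On $A''$ we have $c^*\alpha_l=0$. Hence $dw'=\delta'$ there, and $w'\delta$ is closed there. The form $\alpha_1$ vanishes on all other boundary components of $X^\circ$. Two applications of Stokes' theorem show that the integral equals
$$\pm\int_{\partial A''}\alpha_1\,w'\delta=\pm\int_{L_1\times A''}U\,(w'\delta)(y)=\pm\int_{L_1}w'\delta.$$

If $b^{-1}D_j$ misses $L_1$, this is zero. If $c^{-1}D_l$ misses $L_1$, then $w'$ is constant on $L_1$ and $\int_{L_1}\delta=0$, so it is again zero. In the remaining case, the values of $w'$ at the two opposite crossings of $b^{-1}D_j$ differ by $\pm1$. ∎

### 3.4 The propagator for $\Phi$

Over a neighbourhood of $B\setminus\operatorname{int}B'$, let $\eta$ be the pullback of $\bar\eta$ by $(\rho,F\times F)$. There $U'=(F\times F)^*U$, which is supported in $N'$ when $U$ is thin.

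On $B'\times A\times O$ put
$$\nu=\sum_{i=1}^3(\hat\zeta_i-\zeta_i)\,\alpha_i.$$
Extension by zero makes $\nu$ a smooth closed form on $B'\times(Y_1\setminus(A'\times A'))$. On this set, put
$$\eta=\omega+\nu+(-1)^d\iota^*\nu.\tag{7}$$
By Lemmas 3.2 and 3.3, the two definitions agree near $\partial B'$.

It remains to fill in $\eta$, changing it only inside $\operatorname{int}(B'\times A''\times A'')$. Follow the two steps of Lemma 2.2. The obstruction to extending $U'-U$ with compact support in the part of $N'$ over $\operatorname{int}A'$ lies in $H_{d+k-1}(A')=0$. The obstruction to extending $\eta$ then lies in
$$H_c^d\big(\operatorname{int}(B'\times A''\times A'')\big)\cong H_{2d-3}(A\times A)=0,$$
because $A$ has homotopy dimension $d-2$.

We obtain a based propagator. By Lemma 3.3, it vanishes on $B\times N'_g$ for $g\ne1$ when $N'$ is sufficiently thin. The terms $U'_a\beta_b\eta_c$ in $J(\eta)$ therefore vanish.

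### 3.5 Evaluation

We compute (C1), (C2) and $\int\eta_a\eta_b\eta_c$ together.

Over $B\setminus B'$, each integrand is pulled back by $(\rho,F\times F)$ from a manifold of dimension $2d+1$. If $k\ge2$, it vanishes. If $k=1$, the two intervals contribute with opposite signs.

Over $B'$ there are three kinds of region.

1. Suppose $x\in gA''$ and $y\in hA''$. Then $\eta_a=0$ unless $a=gh^{-1}$, and $\Psi$ is locally constant. All the integrands vanish.

2. Suppose $x$ lies in a translate of $A$ and $y\in X^\circ$, or the same with $x,y$ exchanged. Translating so that $x\in A$, we have
$$\eta_a=a^*\alpha_0+\sum_i\hat\zeta_i\,a^*\alpha_i,\tag{8}$$
and $\Psi$ depends only on $y$. The integrands in (C1) and (C2) have degree at most $2d-4$ along $B'\times A$, which has dimension $2d-3$. So they vanish.

3. Elsewhere $\eta=\omega$ and $\Psi=Q$. The integrands have no component along $B'$, so they vanish.

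Thus $\eta$ is clean, and only the second kind of region contributes to $J$. The part with $x$ in a translate of $A$ contributes
$$\sum_{(a,b,c)}[a,b,c]\int_{B'\times A\times X^\circ}\eta_a\eta_b\eta_c,$$
where the sum is over triples modulo simultaneous right multiplication.

Substitute (8). To have degree $2d-3$ along $B'\times A$, a term must contain $\hat\zeta_1$ once and two factors from $\{\hat\zeta_2,\hat\zeta_3\}$. Each product $\hat\zeta_i\alpha_i$ has degree $d-1$. Lemmas 3.2 and 3.4 therefore give
$$\pm\sum_{\sigma\in S_3}\operatorname{sgn}(\sigma)^{d-1}[\sigma(1,g_2,g_3)].$$

On these regions $\iota^*\eta_a=(-1)^d\eta_{a^{-1}}$ by (7), and $\iota$ has degree $(-1)^d$. The exchanged region thus gives the same sum with all entries inverted, multiplied by $(-1)^{4d}=1$.

Hence $J(\eta)=\pm\Theta(\tau)$, with sign independent of $U$. Choose the sign of $[\gamma]$ to make it positive. This proves Proposition 3.1. ∎

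**Lemma 3.5.** *If $d=4$, the diffeomorphism $f$ representing $\partial\theta$ is smoothly pseudo-isotopic to the identity.*

*Proof.* Attach a 3-handle to $X\times I$ along a copy of $S^2\times D^2$ that lies just outside $A$ and meets it in $I\times\partial E_3$. Then $f\times\mathrm{id}$ extends by the identity over the handle.

The new upper boundary contains $A\cup(I\times E_3)$, where the family $\phi$ isotopes $f$ to the identity. Using this isotopy in a collar, make the extension the identity on the upper boundary.

The attaching sphere is isotopic to the unknotted sphere $L_3$, and its framing is unique because $\pi_2SO(2)=0$. Attach a cancelling 4-handle and extend by the identity. The result is a diffeomorphism of $X\times I$ that restricts to $f$ and to the identity at the two ends. ∎

## 4. Proof of Theorem 2.1

By general position, choose the neighbourhoods $V_j$ for the triples $\tau_j$ inductively with disjoint closures. Proposition 3.1 gives elements $\theta_j$, which commute because their supports are disjoint. Suppose that $\prod\theta_j^{n_j}\in\Gamma_3$. We first treat $d=4$.

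**The family.** There is a relation
$$w(\gamma_1,\dots,\gamma_m)\prod_j\theta_j^{n_j}=1\tag{9}$$
with $\gamma_i\in\Gamma$ and with $w$ in the third term of the lower central series of a free group. Call the $\gamma_i$ and the $\theta_j$ occurring here *letters*. Represent the letters by paths $\Phi^i$, stationary near their ends, using Proposition 3.1 for the theta letters.

The left side of (9) is represented by a concatenation of segments $\Phi^{i_r}\circ h_r$. Each $h_r$ is a homeomorphism with a given homotopy to the identity. Each segment is traversed forwards ($\epsilon_r=1$) or backwards ($\epsilon_r=-1$). Insert a pause between consecutive segments.

By (9), this path extends to a continuous family $\Phi$ over $C=B\times I$ consisting of homeomorphisms near $(\partial B\times I)\cup(B\times1)$. Let $C_0\subset C$ be the union of the pauses and a small closed neighbourhood of those faces. We also write $h_r$ for the induced map of $Y$.

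**Smoothing.** Make the following choices in order.

1. Fix $N$, and choose $N'$ with $\Psi(C\times\overline{N'})\subset N$.
2. Choose a tube $N''$, thin enough for Proposition 3.1, such that $\overline{N''}$ and all $h_r^{-1}(\overline{N''})$ lie in $N'$.
3. Choose $U$ thin enough for Proposition 3.1. Require also that the preimage of its support lie in $N'$ at every parameter in $C_0$, and in $N''$ at both ends of each $\Phi^i$.

The last choice is possible because the maps involved form a compact family of homeomorphisms of $Y_1$ preserving $\Delta$.

All these inclusions persist under sufficiently $C^0$-small perturbations supported in a fixed compact subset of $X$. So we may replace the $h_r$ and the non-theta paths by smooth approximations. We then extend the resulting segments to a smooth approximation of $\Phi$ over $C$. The approximations need not be injective.

By Lemma 2.2, each non-theta path has a based propagator $\eta^i$ for the tube $N''$. For theta paths use Proposition 3.1. Define $\eta$ over $B\times0$ to be $h_r^*\eta^{i_r}$ on the $r$th segment and zero on the pauses. It is a based propagator for $N'$.

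Each $h_r$ induces a proper map of degree one on each quotient of $Y$. So the integrals (C1) and (C2) for $\eta$ are the signed sums of those for the letters. The theta propagators are clean, and every other letter has exponent sum zero. Hence $\eta$ is clean, and Proposition 2.3 gives $J(\eta)\in\mathcal R(X)$.

**Computing $J(\eta)$.** Put $\ell^i=\beta^i|_{s=1}$. For $a\ne b$, the restriction of $\ell^i_b$ to $\Delta_a/\Pi_{ab}$ is a closed compactly supported 2-form, by (2) and (5). It is zero for a theta letter. Define
$$P_{abc}(i,j)=\int_{\Delta_a/\Pi_{abc}}\ell^i_b\,\ell^j_c.$$
This depends only on the two compactly supported cohomology classes. Pullback by $h_r$ does not change these classes, since $h_r$ is equivariantly homotopic to the identity through maps of bounded displacement.

On the $r$th segment,
$$\beta=h_r^*\beta^{i_r}+\sum_{r'<r}\epsilon_{r'}h_{r'}^*\ell^{i_{r'}}-\frac{1-\epsilon_r}{2}\,h_r^*\ell^{i_r}.$$
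Insert this into $\int U'_a\beta_b\eta_c$. The first term contributes to $\epsilon_rJ(\eta^{i_r})$. In each other term, $U'_a$ multiplies a closed form on the tube that vanishes near the ends of the segment. By the Thom isomorphism, that term may be computed on $\Delta_a$. We obtain
$$J(\eta)(a,b,c)=\sum_r\epsilon_rJ(\eta^{i_r})(a,b,c)\ \pm\sum_{\rm cyc}\sum_{i,j}m_{ij}P_{abc}(i,j),\tag{10}$$
where
$$m_{ij}=\sum_{\substack{r'<r\\ i_{r'}=i,\ i_r=j}}\epsilon_{r'}\epsilon_r+\delta_{ij}\,\#\{r:i_r=i,\ \epsilon_r=-1\}.$$

These are the quadratic coefficients of the Magnus expansion $x_i\mapsto1+X_i$ of the word, read in order of traversal. If $i$ and $j$ are both non-theta letters, then $m_{ij}=0$, because $w$ lies in the third term of the lower central series. Otherwise $P_{abc}(i,j)=0$. Thus $J(\eta)=\sum n_j\Theta(\tau_j)$, as required.

**The case $d>4$.** Here $\Gamma_3=1$. Concatenate the theta families and their propagators in one of the $u$-coordinates, reflecting that coordinate for inverses. The resulting propagator is clean. The function $J$ is additive, because $\beta$ is computed along $s$-lines. Choose $N,N',U$ and smooth a null-homotopy as above. Proposition 2.3 completes the proof. ∎

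## 5. The relations for an aspherical manifold

The cohomology groups in (3) need not be small, since nothing is assumed about centralisers in $\pi$. The next result shows that only one dimension of each matters for powers of a single element.

**Proposition 5.1.** *Let $X$ be aspherical, let $g\ne1$, and let $Z$ be the centraliser of $g$. Let $h$ range over the elements of $Z\setminus\{1,g\}$ that have a positive power in $\langle g\rangle$. Then the classes $[\Delta_h]_{1g}$ span a space of dimension at most one.*

*Proof.* **Step 1: reduction to a separating hypersurface.** Put $W=\widetilde X/Z$. Both $\Delta_1/Z$ and $\Delta_g/Z$ are copies of $W$, and their inclusions in $Y_{1g}=Y/Z$ are homotopy equivalences. Taking the part of the boundary in $\Delta_1$ therefore gives an isomorphism
$$H_d(Y/Z,\Delta_1\cup\Delta_g;\mathbb Z)\cong H_{d-1}(W;\mathbb Z).$$
Let $T(z)$ correspond to $z$. We show that $[\Delta_h]_{1g}$ vanishes on $T(z)$ whenever the intersection number $z\cdot g$ is zero. Each of our classes is then a multiple of the functional $z\mapsto z\cdot g$.

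Represent the Poincaré dual of $z$ by a map $\varphi:W\to S^1$ that is constant outside a compact set. Then $z$ is represented by a compact regular level set. The group $K=\ker\varphi_*\subset Z$ contains $g$ and all the elements $h$.

On $\widetilde X/K$, the map $\varphi$ lifts to a real function. Our level set is the disjoint union of the homeomorphic images of finitely many level sets of this function. Each of those is compact and bounds a sublevel set.

The class $T(z)$ is natural under coverings. Also, $[\Delta_h]_{1g}$ pulls back to the sum over the $K$-conjugacy classes in the $Z$-conjugacy class of $h$. So we may replace $W$ by $\widetilde X/K$ and assume that $z=[\partial W_-]$, where $W_-$ is a properly embedded codimension-zero submanifold with compact boundary.

**Step 2: intersection numbers as traces.** Triangulate $W$ finely, with $W_-$ a subcomplex. Let $C_*$ be the simplicial chain complex of $\widetilde X$, a complex of based free $\mathbb ZK$-modules. Give $Y$ the cells $\sigma\times\tau^\vee$, where $\sigma$ is a simplex and $\tau^\vee$ is a dual cell.

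Associate to $\sigma\times\tau^\vee$ the elementary matrix $\tau\mapsto\sigma$. By Poincaré duality, with the usual signs, this identifies cellular $(d+j)$-chains of $Y/K$ with $K$-linear endomorphisms of $C_*$ of degree $j$ that have finitely many nonzero matrix entries. We call such endomorphisms *finite*. The cellular boundary becomes the graded commutator $[\partial,-]$.

Cells of dimension less than $d$ miss all the diagonals. A $d$-cell $\sigma\times\tau^\vee$ meets $\Delta_h$ exactly when $\sigma=h\tau$, and then transversely in one point. As in the Lefschetz formula, the intersection number of a $d$-chain $e$ with the image of $\Delta_h$ is therefore, up to a global sign, the coefficient of $[h]$ in
$$\operatorname{str}(e)=\sum_i(-1)^i\operatorname{tr}(e|_{C_i}).$$
These traces lie in the free abelian group on the conjugacy classes of $K$.

Let $\chi$ be the projection of $C_*$ onto the span $C_+$ of the simplices not lying over $W_-$. Put
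$$\delta=[\partial,\chi]=(1-\chi)\partial\chi.$$
It is finite because $\partial W_-$ is compact. It is a $(d-1)$-cycle in the tube about $\Delta_1$. Projection to the first factor keeps only the cells with $\tau$ top-dimensional, and sends $\delta$ to $\pm[\partial W_-]$. So $\delta$ represents $\pm z$.

Since $\widetilde X$ is contractible and $g$ is central in $K$, there is a $K$-linear chain homotopy $H$ with
$$\partial H+H\partial=1-g.\tag{11}$$
The endomorphism $H\delta$ is finite, and $[\partial,H\delta]=\delta-g\delta$. Here $g\delta$ lies in the tube about $\Delta_g$. Thus $H\delta$ represents $\pm T(z)$. We must show that $[h]$ has coefficient zero in
$$r=\operatorname{str}(H\delta).$$

**Step 3: a congruence.** On $C_+$ put $\partial_+=\chi\partial\chi$, $H_+=\chi H\chi$ and $e=\chi H\delta$. Then $e$ is finite and $\operatorname{str}(e)=r$. Multiplying (11) by $\chi$ on both sides gives
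$$e=(1-g)-[\partial_+,H_+].$$
So $e$ is a chain map of $(C_+,\partial_+)$, and for $n\ge1$,
$$e^{n+1}=(1-g)e^n-[\partial_+,H_+e^n].$$
The last commutator has supertrace zero, because $H_+e^n$ is finite. Hence $\operatorname{str}(e^p)=(1-g)^{p-1}r$.

Now let $p$ be prime, and put $\mathrm{Fr}_p[h]=[h^p]$. Expand the trace of the $p$th power of a finite matrix into monomials. Cyclic permutation preserves the conjugacy class of each monomial, and the nonconstant orbits have size $p$. This gives $\operatorname{str}(e^p)\equiv\mathrm{Fr}_p(r)\pmod p$. Therefore
$$\mathrm{Fr}_p(r)\equiv(1-g)^{p-1}r\pmod p.\tag{12}$$

**Step 4: slopes.** The group $K$ is torsion-free. Say that $[h]$ has *slope* $\nu=n/m$ if $h^m=g^n$ with $m>0$. This is well defined. The classes $[h]$, $[gh]$ and $[h^p]$ either all have slopes or none does. If they do, the slopes are $\nu$, $\nu+1$ and $p\nu$.

Choose $m>0$ such that $h^m\in\langle g\rangle$ for every class with a slope in the finite support of $r$. By Dirichlet's theorem, choose a prime $p\equiv1\pmod m$ dividing no nonzero coefficient of $r$. For these classes,
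$$h^p=g^{(p-1)\nu}h.$$
So (12) holds separately for the part $r_0$ of $r$ in any one $\langle g\rangle$-orbit of classes with slopes. The slopes in such an orbit are distinct and differ by integers.

Suppose $r_0\ne0$, with least slope $\nu_-$ and greatest slope $\nu_+$. Comparing the extreme slopes on the two sides of (12) gives
$$p\nu_-=\nu_-,\qquad p\nu_+=\nu_++p-1.$$
Thus only the slopes $0$ and $1$ occur. Since $K$ is torsion-free and $g$ is central, slope $0$ forces $h=1$ and slope $1$ forces $h=g$. ∎

Fix $t\in\pi\setminus\{1\}$, and let
$$\mathcal T_L=\{(1,t^n,t^m):0<2n<m\le L,\ \gcd(n,m)=1\}.$$
By the standard estimate for sums of Euler's function, $|\mathcal T_L|$ grows quadratically in $L$.

**Corollary 5.2.** *Let $X$ be aspherical. The vectors $(n_\tau)\in\mathbb Z^{\mathcal T_L}$ for which $\sum n_\tau\Theta(\tau)$ agrees on $\mathcal T_L$ with an element of $\mathcal R(X)$ form a subgroup of rank at most $2L$.*

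*Proof.* By $\Pi$-invariance, the values of (3) on $\mathcal T_L$ involve only the functionals $\lambda_{1,t^j}$ with $0<|j|\le L$, evaluated on classes $[\Delta_{t^i}]_{1,t^j}$. By Proposition 5.1, the restriction of $\mathcal R(X)$ to $\mathcal T_L$ has dimension at most $2L$.

It remains to show that the restrictions of the $\Theta(\tau)$, for $\tau\in\mathcal T_L$, are linearly independent. The equation $(a^{-1}b)^m=(a^{-1}c)^n$ is $\Pi$-invariant. So two equivalent triples of the form $(t^i,t^j,t^l)$ have the same ratio $(j-i)/(l-i)$.

Inversion preserves this ratio. Of the six orderings of a triple in $\mathcal T_L$, only the given one has ratio in $(0,1/2)$. Hence the matrix $\big(\Theta(\tau)(\tau')\big)_{\tau,\tau'\in\mathcal T_L}$ is diagonal, with diagonal entries $1$ or $2$. ∎

## 6. Proofs of the main theorems

For aspherical $X$, obstruction theory shows that $\pi_k\mathrm{Map}(X)=0$ unless $k=1$ and $X$ is closed. In that case it is the centre of $\pi$, an abelian group of rank at most $4$. So $\ker\partial$ in (1) has rank at most $4$.

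### Proof of Theorem A

Let $t$ be the class of the given circle. Apply Theorem 2.1 to $\bigcup_L\mathcal T_L$, choosing all the $V_j$ inside the tubular neighbourhood.

By Corollary 5.2, the elements $\theta_\tau$ with $\tau\in\mathcal T_L$ generate an abelian subgroup of $\Gamma/\Gamma_3$ of rank at least $|\mathcal T_L|-2L$. This tends to infinity with $L$. Since $\ker\partial$ has finite rank, the $\partial\theta_\tau$ generate an abelian group of infinite rank.

Choose an infinite independent subfamily. The corresponding families of diffeomorphisms have disjoint supports, and they generate the required $\mathbb Z^\infty$. Lemma 3.5 gives the statement about pseudo-isotopy.

Now let $d=4$. Let $T$ be any subgroup of the topological Torelli group containing the $\partial\theta_\tau$, and put $\Lambda=\partial^{-1}T$. Suppose $H_1(T;\mathbb Q)$ is finite-dimensional. Then so is $H_1(\Lambda;\mathbb Q)$. The group $[\Lambda,\Lambda]/\Lambda_3$ is a quotient of $\bigwedge^2H_1(\Lambda;\mathbb Z)$, so it has finite rank too. Every abelian subgroup of $\Lambda/\Lambda_3$ then has finite rank. Since $\Lambda_3\subset\Gamma_3$, this contradicts the estimate above.

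Apply this to the topological Torelli group and to the image of the smooth one. ∎

### Proof of Theorem B

Suppose that, in either category, the Torelli group is the normal closure of finitely many elements. Choose paths $\Phi^1,\dots,\Phi^m$ in $\mathrm{Map}(X)$ from the identity to representatives of them. Let $\Lambda\subset\Gamma$ be generated by all conjugates $\varphi\Phi^i\varphi^{-1}$ with $\varphi\in\mathrm{Homeo}(X)$.

Every theta element lies in $\Lambda\cdot\ker\partial$. Hence, for any $t\ne1$, the subgroup
$$\Big\{(n_\tau)\in\mathbb Z^{\mathcal T_L}:\prod\theta_\tau^{n_\tau}\in\Lambda\Big\}\tag{13}$$
has rank at least $|\mathcal T_L|-4$. We will find $t$ for which its rank is at most $2L$.

Let $\Omega\subset Y_1$ be the interior of a compact submanifold, large enough to contain $(\Psi^i_s)^{-1}(\Delta)$ for all $i$ and $s$. Since $H_5(Y_1)=0$, there is a relatively compact open set $\Omega'\supset\Omega$ such that $H_5(\Omega)\to H_5(\Omega')$ is zero.

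By (2), the elements $g\ne1$ with $\Omega'_1\cap\Omega'_g\ne\emptyset$ lie in finitely many conjugacy classes. The group $\pi$ is finitely generated and residually finite. So it has a characteristic subgroup $\pi'$ of finite index missing these classes.

A lift of any $\varphi\in\mathrm{Homeo}(X)$ acts on $Y_1$. Because $\pi'$ is characteristic,
$$(\varphi\Omega')_a\cap(\varphi\Omega')_b=\emptyset\qquad\text{whenever }1\ne a^{-1}b\in\pi'.\tag{14}$$

Choose $t\in\pi'\setminus\{1\}$, and take an element of (13). It gives a relation (9) in which $w$ is now an arbitrary word in finitely many conjugates $\varphi\Phi^i\varphi^{-1}$. Repeat the construction of Section 4.

For such a conjugate, start the second step of Lemma 2.2 with the zero extension. If the tubes are thin enough and the smoothing is close enough, both $U'$ and $\kappa=\Psi^*U-U'$ are supported over $\varphi\Omega$. The class of $\kappa$ lies in
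$$H_c^4(\operatorname{int}I\times\varphi\Omega)\cong H_5(\varphi\Omega),$$
and it dies over $\varphi\Omega'$. So the propagator of this letter can be chosen with support over $\varphi\Omega'$.

By (14), whenever $1\ne a^{-1}b\in\pi'$, this propagator satisfies
$$\eta_a\eta_b=0,\qquad U'_a\eta_b=0,\qquad\ell_b|_{\Delta_a}=0.$$
The concatenated propagator therefore satisfies (C2) for those pairs. Formula (10) gives $J=\sum n_\tau\Theta(\tau)$ on triples in $\pi'$. By the second part of Proposition 2.3 and Corollary 5.2, the group (13) has rank at most $2L$. For large $L$ this is a contradiction.

Finally, the kernel of a surjection from a finitely generated group to a finitely presented group is normally finitely generated. For $T^4$, the quotient of the mapping class group by the Torelli group is $GL_4(\mathbb Z)$. For a product of two surfaces of genus at least two, the quotient contains the product of their mapping class groups with finite index. Both quotients are finitely presented, so the mapping class groups are not finitely generated. ∎

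### Proof of Theorem C

By Theorem 2.1, it suffices to show that $\mathcal R(X)=0$ and that $\ker\partial$ is finite.

1. For $T^d$ we have $Y_{bc}\cong T^d\times\mathbb R^d$, with $\Delta_a=T^d\times\{a\}$. A ray from $a$ missing $b$ and $c$ shows that $[\Delta_a]_{bc}=0$. Translations realise all of $\pi_k\mathrm{Map}(T^d)$, so $\partial$ is injective.

2. Here $Y_{bc}$ and both its diagonals are homotopy equivalent to circles. The relative cohomology groups in (3) therefore vanish. The group $\pi$ is not cyclic, so its centre is trivial and $\partial$ is injective.

3. Write points of $\widetilde X$ as $(z,v)$ with $v\in\mathbb R$. The diagonal $\Delta_a$ bounds the properly embedded manifold
$$\{((z,v),(z',v')):z=az',\ v\le v'\}.$$
These manifolds are disjoint and locally finite, and they are permuted by $\Pi$. So $[\Delta_a]_{bc}=0$.

   If $M$ is aspherical, then $\pi_1\mathrm{Map}(X)=0$. Otherwise $M$ is closed and covered by $S^3$, and
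$$\pi_1\mathrm{Map}(X)\cong\pi_2(\mathrm{Map}(M,M),\mathrm{id}).$$
By obstruction theory, this group is built from subquotients of $H^j(M;\pi_{j+2}S^3)$ for $0\le j\le3$. These groups are finite, since $\pi_2S^3=0$, $H^1(M;\mathbb Z)=0$ and $\pi_4S^3\cong\pi_5S^3\cong\mathbb Z/2$. ∎

## References

- [Ba] H. Bass, *Euler characteristics and characters of discrete groups*, Invent. Math. 35 (1976), 155–196.
- [BG1] R. Budney and D. Gabai, *Knotted 3-balls in $S^4$*, arXiv:1912.09029.
- [BG2] R. Budney and D. Gabai, *On the automorphism groups of hyperbolic manifolds*, Int. Math. Res. Not. 2025, no. 7, rnaf083.
- [Ch] J. C. Cha, *Topological mapping class groups of non-simply connected 4-manifolds*, arXiv:2610.26400.
- [GN] D. Galvin and I. Nonino, *Pseudo-isotopy versus isotopy for homeomorphisms of 4-manifolds*, arXiv:2506.11905.
- [KLMM] H. Konno, J. Lin, A. Mukherjee and J. Muñoz-Echániz, *Exotic diffeomorphisms on closed aspherical 4-manifolds*, arXiv:2610.21083.
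- [KT] G. Kuperberg and D. Thurston, *Perturbative 3-manifold invariants by cut-and-paste topology*, arXiv:math/9912167.
- [Le] C. Lescop, *On the cube of the equivariant linking pairing for knots and 3-manifolds of rank one*, preprint, 2010.
- [LM] J. Lobo Fernandes and S. Muñoz-Echániz, *Diffeomorphism groups of solid tori and the rational pseudoisotopy stable range*, arXiv:2602.08140.
- [Lü] W. Lück, *Survey on the Farrell–Jones Conjecture*, arXiv:2507.11337.
- [LXZ] J. Lin, Y. Xie and B. Zhang, *Pseudo-isotopies of 3-manifolds with infinite fundamental groups*, preprint, 2026.
- [Ni] W. Niu, *Mapping class groups of negatively curved four-manifolds*, arXiv:2609.24562.
- [OW] Y. Ohta and T. Watanabe, *Unstable pseudo-isotopies of spherical 3-manifolds*, arXiv:2303.13877.
- [Wa] T. Watanabe, *Theta-graph and diffeomorphisms of some 4-manifolds*, arXiv:2005.09545.
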